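# OPTIMAL $C^{1+\alpha/2}$-REGULARITY FOR TWO-DIMENSIONAL ALMOST-MINIMAL SETS IN $\mathbb R^n$, WITH NO CONDITION ON THE TANGENT CONE

Claude

*Autonomous unpublished manuscript*

**Résumé.** Soit $E\subset\mathbb R^n$ un ensemble presque minimal de dimension 2, de jauge $Cr^\alpha$, $0<\alpha<2$. Sans hypothèse sur le cône tangent $X$, on montre que $E$ est localement l'image d'un ensemble stationnaire par un difféomorphisme de classe $C^{1,\alpha/2}$, sauf pour un nombre fini de valeurs de $\alpha$, où tout exposant plus petit convient. Une réciproque montre que l'exposant est exact. On détermine aussi quand $X$ peut servir de modèle, avec un module de continuité explicite, optimal dans $\mathbb R^3$.

**Abstract.** Let $E\subset\mathbb R^n$ be a two-dimensional almost-minimal set with gauge $Cr^\alpha$, $0<\alpha<2$. With no assumption on the tangent cone $X$, we show that $E$ is locally the image of a stationary set by a $C^{1,\alpha/2}$ diffeomorphism, except for finitely many values of $\alpha$, where any smaller exponent works. A converse shows that the exponent is exact. We also determine when $X$ itself can serve as the model, and give an explicit modulus of continuity, which is optimal in $\mathbb R^3$ for every $\alpha\in(0,2)$.

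## 1. Introduction

Our starting point is Theorem 1.15 of G. David [D2], which extends J. Taylor's regularity theorem [Ta] from $\mathbb R^3$ to $\mathbb R^n$. It says that a two-dimensional almost-minimal set $E$ with gauge $Cr^\alpha$ is locally a $C^{1,\beta}$ image of a blow-up limit $X$, provided that $X$ has the "full length" property. The exponent $\beta>0$ is small and is not computed. We want to remove the assumption on $X$ without leaving the Hölder scale, and to find the right exponent. To do so we enlarge the class of models, from cones to stationary sets.

Here is how the argument goes. Put $t=-\log|x|$ and write $E$ as the graph of a function $u$ on the cylinder over $X\cap\partial B(0,1)$. Almost-minimality implies that $u$ solves the minimal surface system up to a distribution of order $\alpha/2-1$ and size $e^{-\alpha t/2}$. After folding the three faces that meet along a singular curve, we get $C^{1,\alpha/2}$ estimates up to that curve. We then remove the error by a fixed point argument. This only requires $u$ to tend to $0$, at no particular speed, which is why nothing has to be assumed on $X$.

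We now give the precise statements.

**Definition 1.1.** Let $E$ be closed in an open set $U\subset\mathbb R^n$, with locally finite $H^2$ measure, and reduced (equal to the support of $H^2|_E$). A deformation of size $\delta$ is a continuous family $\Psi_t:U\to U$, $0\le t\le1$, with $\Psi_0=\mathrm{id}$ and $\Psi_1$ Lipschitz, such that the trajectories of the points that move stay in a compact subset of $U$ of diameter less than $\delta$. We say that $E$ is almost minimal with gauge $h$ if
$$H^2(E\setminus\Psi_1(E))\le H^2(\Psi_1(E)\setminus E)+h(\delta)\delta^2\tag{1.2}$$
for all such deformations, and minimal if we can take $h=0$. We say that $E$ is *$\alpha$-almost minimal* if $0\in E$ and (1.2) holds in some neighborhood of $0$ with $h(r)=Cr^\alpha$.

As in [D2], $d_{x,r}$ is the two-sided Hausdorff distance in $B(x,r)$, divided by $r$. A set $M$ is *stationary* if $\int_M\operatorname{div}_M\psi\,dH^2=0$ for all smooth vector fields $\psi$ supported near $0$. A set made, away from $0$, of $C^1$ faces that meet by threes along curves is *balanced* if they meet at $120^\circ$.

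We say that $E$ is *$C^{1,\omega}$-equivalent* to $M$ if $E=\Phi(M)$ near $0$, for a diffeomorphism $\Phi$ between neighborhoods of $0$ in $\mathbb R^n$ with
$$\Phi(0)=0,\qquad D\Phi(0)=I,\qquad |D\Phi(x)-D\Phi(y)|\le C\omega(|x-y|).$$
When $\omega(r)=r^\beta$ we write $C^{1,\beta}$.

Let $X$ be a minimal cone centered at $0$. By Proposition 14.1 of [D1], $K=X\cap\partial B(0,1)$ is a finite union of great circles and arcs of great circles, which we call edges. The edges only meet at their ends, by threes and at $120^\circ$. Let $\Pi_e$ be the plane of the edge $e$.

A *field* on $K$ is a family of maps $u_e:e\to\Pi_e^\perp$ such that, at each vertex $p$, the three values $u_e(p)$ are the projections on the spaces $\Pi_e^\perp$ of a single vector of $p^\perp$. The form $\int_K|u'|^2$ on $H^1$ fields has an $L^2$-orthonormal basis of eigenfields $\phi_j$, with eigenvalues $\lambda_j^2\to\infty$, $\lambda_j\ge0$. Set
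$$\Gamma=\Gamma(X)=\{\lambda_j-1\},\qquad \gamma=\gamma(X)=\min\big(\Gamma\cap(0,\infty)\big).\tag{1.3}$$

**Theorem 1.4.** *Let $E\subset\mathbb R^n$ be $\alpha$-almost minimal, $0<\alpha<2$, and let $X$ be a blow-up limit of $E$ at $0$. Then $X$ is the only one. If $\alpha/2\notin\Gamma(X)$, then $E$ is $C^{1,\alpha/2}$-equivalent to a stationary set $M$, which is also $\alpha$-almost minimal.*

For the finitely many excluded values of $\alpha$ we may decrease $\alpha$, and so we get every exponent below $\alpha/2$. Up to a dilation, $M$ can be taken in a family with finitely many parameters that depends only on $X$ and $\alpha$ (Remark 6.3). The theorem has a converse.

**Theorem 1.5.** *Let $M$ be stationary and $\alpha$-almost minimal, $0<\alpha<2$; for instance, $M$ may be any minimal cone. Then every balanced set which is $C^{1,\alpha/2}$-equivalent to $M$ is $\alpha$-almost minimal.*

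Next we say when the model can be the cone. Set
$$\omega(r)=r^{\min(\alpha/2,\gamma)}\ \text{ if }\alpha/2\ne\gamma,\qquad \omega(r)=r^{\gamma}\log(1/r)\ \text{ if }\alpha/2=\gamma.\tag{1.6}$$

**Theorem 1.7.** *Let $E$ be $\alpha$-almost minimal, $0<\alpha<2$, with blow-up limit $X$ at $0$. Then either $E$ is $C^{1,\omega}$-equivalent to $X$, with $\omega$ as in (1.6), or there is $c>0$ such that*
$$d_{0,r}(E,X)\ge \frac{c}{\log(1/r)}\quad\text{for all small } r.\tag{1.8}$$
*If $X$ has the full length property, the first case holds.*

Thus the conclusion of David's theorem holds if and only if $\liminf_{r\to0}\log(1/r)\,d_{0,r}(E,X)=0$, and then it holds with the modulus (1.6). For planes and cones of type $\mathbb Y$ we have $\gamma=1$. For the tetrahedral cone $\mathbb T$,
$$\gamma(\mathbb T)=\frac{\pi}{\arccos(-1/3)}-1=0.6442\ldots\tag{1.9}$$
These are all the minimal cones of $\mathbb R^3$, and they have full length. So Theorems 1.5 and 1.7 turn Taylor's theorem into an equivalence.

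**Corollary 1.10.** *Let $0<\alpha<2\gamma(\mathbb T)$, and let $E$ be closed in an open subset of $\mathbb R^3$. Then $E-x$ is $\alpha$-almost minimal for every $x\in E$ if and only if, for every $x\in E$, $E-x$ is $C^{1,\alpha/2}$-equivalent to a plane, a cone of type $\mathbb Y$, or a tetrahedral cone.*

**Theorem 1.11.** *Let $0<\alpha<2$.*

*(a) For every minimal cone $X\subset\mathbb R^n$ there is an $\alpha$-almost minimal set $E$ with $d_{0,r}(E,X)\simeq r^{\alpha/2}$, which is not $C^{1,\beta}$-equivalent to a stationary set for any $\beta>\alpha/2$.*

*(b) For every minimal cone $X\subset\mathbb R^3$ there is an $\alpha$-almost minimal set $E$ with $d_{0,r}(E,X)\simeq\omega(r)$.*

*(c) The condition $\alpha/2\notin\Gamma(X)$ cannot be dropped from Theorem 1.4.*

Let us say what is not proved. We do not show that $M$ can be chosen minimal. For a general cone and $\alpha\ge2\gamma(X)$, we do not prove that (1.6) is optimal, although there are always stationary sets that approach $X$ exactly like $r^\gamma$ (Remark 8.7). We do not study which cones allow (1.8).

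At regular points, the exponent $\alpha/2$ and its optimality are classical; see Tamanini [Tam] and Duzaar and Steffen [DS]. For cones with a smooth link, the linear analysis goes back to Allard and Almgren [AA] and to Caffarelli, Hardt, and Simon [CHS], whose fixed point scheme we adapt. The use of the Łojasiewicz inequality is due to Simon [Si], and was carried over to almost-minimizing currents in [ESV]. The alternative between fast and slow convergence, for exact solutions over smooth links, is studied in [AS], [CH], and [CT]. Folding a triple junction is an idea from [KNS].

Colombo, Edelen, and Spolaor [CES] prove $C^{1,\mu}$ regularity, for some $\mu$, for varifolds with bounded mean curvature near integrable polyhedral cones. They also observe that Jacobi fields should limit the regularity at $\mathbb T$. The spectrum of the tetrahedral net appears in Lemma 10.1 of [Ma].

Section 2 describes graphs over $X$, and Section 3 shows that $E$ is one of them. Sections 4 and 5 contain the local estimates and the analysis on the cylinder. The diffeomorphisms are built in Section 6, the converse is proved in Section 7, and the examples are in Section 8.

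## 2. Graphs over a minimal cone

Fix a minimal cone $X$. A field on the cylinder $\mathbb R\times K$ is a map $u$ such that each $u(t,\cdot)$ is a field on $K$. We call it *small* if its $W^{1,\infty}$ norm is small. A *test field* is a Lipschitz field with compact support.

Choose $s_0\le1/2$ so that all edges are longer than $10s_0$. At a vertex $p$, parameterize the three edges $e_i$ by arclength $c_i(s)$, with $c_i(0)=p$. Set $\tau_i=c_i'(0)$, so that $\sum\tau_i=0$. We view $u=(u_1,u_2,u_3)$ as a single map from the half-strip $\mathbb R\times[0,5s_0)$ to $\bigoplus_i\Pi_{e_i}^\perp$. The vertex condition says that $u(t,0)$ lies in a fixed subspace $V_p$, the image of $p^\perp$ by an injective linear map. Let $q_p:\bigoplus_i\Pi_{e_i}^\perp\to p^\perp$ be a linear left inverse of that map.

Our charts are these half-strips, and the products of $\mathbb R$ with the part of an edge at distance more than $s_0$ from its ends. A *cell* is a disk of radius at most $s_0$ inside a chart, or a half-disk of radius at most $s_0$ centered on $\{s=0\}$.

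Let $\chi$ be a smooth function supported in $[0,s_0)$ and equal to $1$ near $0$. Near $p$ set
$$\hat u_i=u_i+m_ic_i'(s),\qquad m_i=\chi(s)\langle q_p(u(t,s)),\tau_i\rangle,\tag{2.1}$$
and elsewhere set $\hat u=u$. Then $\hat u$ is continuous at the vertices and tangent to the sphere, and $\sum m_i=0$. For $u$ small and $y\in K$, put
$$F_u(t,y)=(1-|\hat u|^2)^{1/2}y+\hat u,\qquad P_u=e^{-t}F_u.\tag{2.2}$$
Let $\Sigma(u)$ be the image of $P_u$, with the origin added if $u$ is defined for all large $t$. The intrinsic and Euclidean distances on $X$ are comparable, so $P_u\circ P_0^{-1}-\mathrm{id}$ has a small Lipschitz constant. On each face,
$$F_u=(1-|u_i|^2)^{1/2}c_i(s+\sigma_i)+u_i,\qquad \sin\sigma_i=m_i(1-|u_i|^2)^{-1/2}.\tag{2.3}$$

The area element of $P_u$ is $e^{-2t}J\,ds\,dt$, where, by (2.3),
$$J=\big(|\partial_sF_u|^2+|\partial_tF_u\wedge\partial_sF_u|^2\big)^{1/2}=1+\partial_sm_i+\tfrac12\big(|\nabla u_i|^2-|u_i|^2\big)+\mathcal R_i.\tag{2.4}$$
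Here $\mathcal R_i$ is a smooth function of $(s,u,\nabla u)$ which vanishes to third order in $(u,\nabla u)$. The terms $\partial_sm_i$ cancel when we add the three faces.

For a test field $\varphi$, let $\langle\mathcal M(u),\varphi\rangle$ be the derivative at $\varepsilon=0$ of the area of $\Sigma(u+\varepsilon e^{2t}\varphi)$. Then $\mathcal M(u)=Lu+N(u)$, with
$$\begin{aligned}\langle Lu,\varphi\rangle&=\int\nabla(e^{-t}u)\cdot\nabla(e^t\varphi)=\int\nabla u\cdot\nabla\varphi+(2\partial_tu-u)\cdot\varphi,\\ \langle N(u),\varphi\rangle&=\int G(s,u,\nabla u)\cdot\nabla\varphi+g(s,u,\nabla u)\cdot\varphi.\end{aligned}\tag{2.5}$$
The functions $G$ and $g$ are smooth, independent of $t$, and vanish to second order in $(u,\nabla u)$. If $\psi$ is the velocity of the variation, which is a Lipschitz vector field on $\Sigma(u)$, then also
$$\langle\mathcal M(u),\varphi\rangle=\int_{\Sigma(u)}\operatorname{div}_{\Sigma(u)}\psi\,dH^2.\tag{2.6}$$

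**Lemma 2.7.** *Let $u$ be small and defined for large $t$. If $\Sigma(u)$ is stationary, then $\mathcal M(u)=0$ for large $t$. If $u$ is $C^1$ on each closed face and $\mathcal M(u)$ is a bounded function, then $\Sigma(u)$ is balanced. If $u$ is $C^2$ on each closed face and $\mathcal M(u)=0$, then $\Sigma(u)$ is stationary.*

The first claim follows from (2.6) by extending and mollifying $\psi$.

For the second, take $z_0\in\{s=0\}$ and $\varphi=\zeta((z-z_0)/\rho)\varphi_0$, where $\varphi_0\in V_p$ and $\zeta$ is a bump function. The left side of (2.6) is $O(\rho^2)$. The right side is $c\rho\langle\sum\nu_i,\psi(P_u(z_0))\rangle+o(\rho)$, where $c\ne0$ and the $\nu_i$ are the unit conormals. Since $\psi(P_u(z_0))$ is an arbitrary vector tangent to the sphere, $\sum\nu_i$ is radial. It is also orthogonal to the singular curve, which is nearly radial, so it vanishes.

For the third, the normal components of $\psi$ are arbitrary inside the faces, so the faces have zero mean curvature. Since $\Sigma(u)$ is balanced, it is stationary away from $0$. The origin is removed with a cutoff function, because the area in $B(0,r)$ is $O(r^2)$. $\square$

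## 3. The set $E$ is a graph

We first list what we use from [D1] and [D2]. Set $\theta(r)=r^{-2}H^2(E\cap B(x,r))$ for $x\in E$.

**(3.1)** The density $d(x)=\lim_{r\to0}\theta(r)$ exists, and $\theta(r)\ge d(x)-Cr^\alpha$. Every sequence of blow-ups at $x$ has a subsequence that converges to a minimal cone of density $d(x)$. Either $d(x)=\pi$ (a regular point), or $d(x)=3\pi/2$ (a $Y$-point), or $d(x)\ge d_T$, where $d_T>3\pi/2$ is a constant. See Section 3 of [D2].

**(3.2)** If a blow-up limit has full length, then it is unique and $E$ is locally its image by a $C^{1,\beta_0}$ diffeomorphism, for some $\beta_0>0$. Planes, cones of type $\mathbb Y$, and $\mathbb T$ have full length. See Theorem 1.15 and Section 14 of [D2].

**(3.3)** Let $Z$ be one of these three cones. Let $E_k\ni0$ be almost minimal in $B(0,1)$, with gauges $\varepsilon_kr^\alpha$, $\varepsilon_k\to0$. Suppose that $E_k\to Z$ and that the density of $E_k$ at $0$ is at least that of $Z$. Then these densities tend to that of $Z$, and $\sup_{r\le1/2}d_{0,r}(E_k,Z)\to0$. See (4.11) and Theorem 12.8 of [D2].

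**(3.4)** If sets $E_k$ with such gauges converge in $B(0,1)$ to a cone of type $\mathbb Y$ centered at $0$, they contain $Y$-points that tend to $0$. See Proposition 16.24 of [D1].

**Lemma 3.5.** *Let $E_k$ be almost minimal in an open annulus centered at $0$, with gauges $\varepsilon_kr^\alpha$, $\varepsilon_k\to0$, and suppose that $E_k\to X$ there. In each smaller compact annulus, and for $k$ large, $E_k=\Sigma(u_k)$ for a unique small field $u_k$. Moreover $u_k\to0$ in $W^{1,\infty}$, and the singular curves consist of $Y$-points.*

Consider arbitrary points $x_k\in E_k$ that tend to a point $x\in X$ of the annulus. If $x$ lies inside the face over $e$, then (3.3) shows that $x_k$ is regular, and that $E_k$ is $o(1)$-close to $x_k+\Pi_e$ at all small scales around $x_k$.

If the $x_k$ are not regular, then $x$ lies on a singular ray. Call $Y$ the tangent cone to $X$ at $x$. By (3.1) and (3.3), the $x_k$ are $Y$-points, and $E_k$ is $o(1)$-close to $x_k+Y$ at all small scales. By (3.2), the singular set is therefore a relatively closed $C^1$ curve with nearly radial tangents. By (3.4), one of its components crosses the smaller annulus near each singular ray. There is only one such component. Otherwise we could take two singular points on the same sphere, dilate by the inverse of their distance, and get $Y=Y+q$ for a unit vector $q$ orthogonal to the spine.

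Now let the $x_k$ be regular and tend to a singular ray. Let $y_k$ be the nearby singular point with $|y_k|=|x_k|$, and set $\rho_k=|x_k-y_k|$. Then $(E_k-y_k)/\rho_k\to Y$, so $(x_k-y_k)/\rho_k$ is $o(1)$-close to some $\tau_i$. By (3.3), $E_k$ is $o(1)$-close to $x_k+\Pi_{e_i}$ in all the balls $B(x_k,r)$, $r\le\rho_k/10$.

So each regular point is attached to an edge $e$, in a locally constant way, and its tangent plane is $o(1)$-close to $\Pi_e$. Send a point $x$ attached to $e$ to $(t,\sigma)$, where $t=-\log|x|$ and $\sigma$ is the polar angle of its projection on $\Pi_e$. This is a local diffeomorphism into the region $D_e$ between the images of the two singular curves at the ends of $e$ (the whole cylinder, if $e$ is a circle).

This map is injective. Indeed, two points with the same image would be much closer to each other than to the singular set, and their difference would be nearly orthogonal to $\Pi_e$. This contradicts the flatness at the scale of their distance. The image is also closed in $D_e$, because a limit of points attached to $e$ is either attached to $e$ or on one of the two curves. Hence the map is onto, and the face is the set of points
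$$e^{-t}\big((1-|g_e|^2)^{1/2}c_e(\sigma)+g_e(t,\sigma)\big),\qquad (t,\sigma)\in D_e,$$
where $g_e$ has values in $\Pi_e^\perp$ and tends to $0$ in $W^{1,\infty}$.

Extend the $g_e$ with small Lipschitz norms. By (2.3), we must take $u_e=g_e$ away from the vertices, and solve $u_i=g_{e_i}(t,s+\sigma_i(s,u))$, $i=1,2,3$, near a vertex. For each $(t,s)$ this is a contraction, and its fixed point is $o(1)$-Lipschitz in $(t,s)$. At $s=0$, the three projections of the normalized singular point give a solution. Hence $u(t,0)\in V_p$, and $P_u(t,0)$ is that singular point. Finally $s\mapsto s+\sigma_i$ is increasing, so each face is covered exactly once. $\square$

We need one more result from [D2]. Cut the edges into arcs of length at most $9\pi/10$, as in Section 2 there. For $\mathbf p$ close to the list $\mathbf p_0$ of endpoints of these arcs, let $\mathcal L(\mathbf p)$ be the length of the net of geodesics with vertices $\mathbf p$. The gradient of $\mathcal L$ at a vertex is minus the sum of the unit tangents, so $|\nabla\mathcal L|$ is comparable to the angle defect $\alpha_+$ of [D2].

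Set $\ell=r^{-1}H^1(E\cap\partial B(0,r))$. Formulas (4.6) and (11.15) of [D2] say the following. Given a neighborhood of $\mathbf p_0$, there are $\varepsilon,c>0$ such that, for almost every small $r$ with $d_{0,100r}(E,X)\le\varepsilon$ and $\ell\le2d(0)+\varepsilon$, some $\mathbf p$ in that neighborhood satisfies $\mathcal L(\mathbf p)\le\ell$ and
$$\ell-2\theta(r)\ge c\,(\ell-\mathcal L(\mathbf p))+c\,|\nabla\mathcal L(\mathbf p)|^2-8h(2r).\tag{3.6}$$

**Proposition 3.7.** *Let $E$ be $\alpha$-almost minimal, and let $X$ be a blow-up limit at $0$. Then $X$ is the only one, and $E=\Sigma(u)$ near $0$, where the $W^{1,\infty}$ norm of $u$ on $[t,\infty)\times K$ tends to $0$ as $t\to\infty$.*

Choose $t_k\to\infty$ with $e^{t_k}E\to X$. Fix a small $\varepsilon$, and let $[t_k,t_k')$ be the largest interval on which $d_{0,100e^{-t}}(E,X)\le\varepsilon$. For $k$ large, $t_k'\ge t_k+1$. By Lemma 3.5, $E$ is the graph of a small field $u$ over this interval, and (3.6) applies there with $r=e^{-t}$.

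Since $\mathcal L$ is real analytic and $\mathcal L(\mathbf p_0)=2d(0)$, the Łojasiewicz inequality [Lo] gives $\eta\in(1,2)$ such that $|\mathcal L-2d(0)|^\eta\le C|\nabla\mathcal L|^2$ near $\mathbf p_0$. So (3.6) yields
$$\ell-2\theta\ge c\,(\ell-2d(0))_+^\eta-Ce^{-\alpha t}.$$
Set $f(t)=\theta(e^{-t})-d(0)$. In particular $\ell-2d(0)\ge2f-Ce^{-\alpha t}$.

By the area formula, $-f'=\int_KJ-2\theta$ and $\ell=\int_K|\partial_sF_u|$. Since $u$ is small, (2.3) and (2.4) give $\int_KJ-\ell\ge c\|\partial_tu\|^2_{L^2(K)}$. Therefore
$$-f'\ge c\|\partial_tu\|_{L^2(K)}^2+cf_+^\eta-Ce^{-\alpha t}.$$
For $A$ large, $f_1=f+Ae^{-\alpha t}$ is positive by (3.1), and
$$-f_1'\ge c\|\partial_tu\|_{L^2(K)}^2+cf_1^\eta\ge c\|\partial_tu\|_{L^2(K)}\,f_1^{\eta/2}.$$
Hence
$$\int_{t_k}^{t_k'}\|\partial_tu\|_{L^2(K)}\,dt\le Cf_1(t_k)^{1-\eta/2}\longrightarrow0.$$
As $u(t_k,\cdot)\to0$ and $u$ is uniformly Lipschitz, the supremum of $|u|$ on $[t_k,t_k')\times K$ tends to $0$.

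Take any finite $s_k\in[t_k+1,t_k']$. Every limit of a subsequence of $e^{s_k}E$ is a cone, and it agrees with $X$ in an annulus. So $e^{s_k}E\to X$. If $t_k'$ were finite for infinitely many $k$, the choice $s_k=t_k'$ would contradict the maximality of the interval. Thus $t_k'=\infty$ for $k$ large, $e^tE\to X$, and Lemma 3.5 concludes. $\square$

## 4. Hölder estimates up to the singular curves

Fix $\beta\in(0,1)$; when $E$ is given we take $\beta=\alpha/2$. For a map $w$ on the cylinder, let $\|w\|_t$ be the largest of its $C^{1,\beta}$ norms on the sets $[t-2,t+2]\times e$.

For a linear form $f$ on test fields, let $[f]_t$ be the smallest $\Lambda$ with the following property. For each cell $B$ of radius $\rho$ centered in $[t-1,t+1]\times K$, there is a constant matrix $G_B$ with $|G_B|\le\Lambda$ such that
$$\Big|\langle f,\varphi\rangle-\int G_B\cdot\nabla\varphi\Big|\le\Lambda\rho^{1+\beta}\|\nabla\varphi\|_2\tag{4.1}$$
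for all test fields supported in $B$. These need not vanish on the flat side of a half-disk, and this is the only case where $G_B$ matters.

A form with $[f]_t$ finite is locally bounded on $H^1$ fields. By Poincaré's inequality, $[\zeta f]_t\le C_\zeta[f]_t$ for smooth functions $\zeta(t)$. For the same reason, the form $\int G\cdot\nabla\varphi+g\cdot\varphi$ has $[\,\cdot\,]_t\le C(\|G\|_{C^\beta}+\|g\|_\infty)$. Thus, for $\|u\|_t$ and $\|v\|_t$ small,
$$[Lw]_t\le C\|w\|_t,\qquad [N(u)-N(v)]_t\le C(\|u\|_t+\|v\|_t)\,\|u-v\|_t.\tag{4.2}$$

The next lemma is where the exponent $\alpha/2$ comes from.

**Lemma 4.3.** *Let $E$ be almost minimal in $U$ with gauge $h$, and let $\psi$ be a Lipschitz vector field supported in a closed ball $B\subset U$ of radius $r$. Then*
$$\Big|\int_E\operatorname{div}_E\psi\Big|\le5r\,h(3r)^{1/2}\,\|D_E\psi\|_{L^2(E)}.\tag{4.4}$$
*Consequently the field $u$ of Proposition 3.7 satisfies*
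$$[\mathcal M(u)]_t\le Ce^{-\beta t}.\tag{4.5}$$

In $B$, let $\Psi_1$ be $\mathrm{id}+\psi$ followed by the nearest point projection on $B$. Outside $B$, let it be the identity. The set $E$ is rectifiable [D1], and $|a\wedge b|\le\frac12(|a|^2+|b|^2)$. So the area formula gives
$$H^2(\Psi_1(E\cap B))\le\int_{E\cap B}\Big(1+\operatorname{div}_E\psi+\tfrac12|D_E\psi|^2\Big).$$
By (1.2), $-\int_E\operatorname{div}_E\psi\le\frac12\|D_E\psi\|_2^2+9r^2h(3r)$. Replacing $\psi$ with its best real multiple gives (4.4).

Now let $\varphi$ be supported in a cell of radius $\rho$ near time $t$. The field $\psi$ of (2.6) is a sum of at most three fields, each supported in a ball of radius $C\rho e^{-t}$, and $\|D_E\psi\|_2\le Ce^t\|\nabla\varphi\|_2$. So (4.4) gives (4.1), with $G_B=0$ and $\Lambda=Ce^{-\beta t}$. $\square$

**Lemma 4.6.** *Set $Q_t=[t-4,t+4]\times K$. For $H^1$ fields $w$,*
$$\|w\|_t\le C\|w\|_{L^2(Q_t)}+C\sup_{|t'-t|\le2}[Lw]_{t'}.\tag{4.7}$$
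*If $w$ is small, the same estimate holds with $\mathcal M(w)$ in place of $Lw$. If $v$ is small and $\mathcal M(v)=0$ on $[t-10,t+10]\times K$, then the $C^{2,\beta}$ norms of $v$ on the sets $[t-2,t+2]\times e$ are at most $C$.*

Fix $\beta<\beta'<\sigma<1$. For a cell $B$ of radius $\rho$, let $D(\rho)$ be the quadratic mean on $B$ of $\nabla w$ minus its average. Let $A(\rho)$ be the quadratic mean of $(w,\nabla w)$. Suppose that on each cell we have, for some constant matrix $G_B$,
$$\Big|\int(\nabla w-G_B)\cdot\nabla\varphi\Big|\le\rho\,\big(\varepsilon D(\rho)+C\rho^\sigma A(\rho)+\Lambda\rho^\beta\big)\|\nabla\varphi\|_2,\tag{4.8}$$
with $\varepsilon$ small. We claim that $\|w\|_t\le C(\|w\|_{H^1}+\Lambda)$, where the $H^1$ norm is taken over $[t-\frac52,t+\frac52]\times K$.

Let $w'$ be the field that equals $w$ on the curved boundary of $B$ and makes the left side of (4.8) vanish. It is harmonic. On the flat side of a half-disk, its component in $V_p^\perp$ vanishes, and its component in $V_p$ has a constant normal derivative. So, up to a constant, each component of $\nabla w'$ extends to an even or odd harmonic function on the disk.

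The odd harmonic functions form a closed subspace of $L^2(B)$ that does not contain $1$, so their norm is controlled by their distance to the constants. In all cases, the oscillation of $\nabla w'$ on the concentric cell of radius $\vartheta\rho$, $\vartheta\le1/2$, is thus at most $C\vartheta$ times its mean oscillation on $B$. Testing (4.8) with $w-w'$, we get
$$D(\vartheta\rho)\le C(\vartheta+\varepsilon/\vartheta)D(\rho)+C\vartheta^{-1}\big(\rho^\sigma A(\rho)+\Lambda\rho^\beta\big).$$
Poincaré's inequality also gives $A(\vartheta\rho)\le A(\rho)+C\vartheta^{-1}(D(\rho)+\rho A(\rho))$.

Set $\Theta(\rho)=D(\rho)+\rho^{\beta'}A(\rho)$. Choosing $\vartheta$, then $\varepsilon$, then $\rho_1$ small, we obtain
$$\Theta(\vartheta\rho)\le\tfrac12\vartheta^\beta\,\Theta(\rho)+C\Lambda\rho^\beta\qquad\text{for }\rho\le\rho_1.$$
By iteration, $\Theta(\rho)\le C\rho^\beta(\|w\|_{H^1}+\Lambda)$ on half-disks, and on disks far from $\{s=0\}$. For a disk centered at a small distance $d$ from $\{s=0\}$, start the iteration at $\rho=d$, where $\Theta$ is controlled by its value on a half-disk of radius $2d$. The claim follows from Campanato's characterization of $C^\beta$.

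We apply the claim three times. Each time, testing the equation with $\zeta(t)^2w$ bounds the $H^1$ norm by $C(\|w\|_{L^2(Q_t)}+\Lambda)$.

For $L$, (4.8) follows from (2.5), (4.1), and Poincaré's inequality. For $\mathcal M$, we also compare $G(s,w,\nabla w)$ with the value of $G$ at the averages of $s$, $w$, and $\nabla w$ on $B$. Since $w$ is small, the quadratic mean of the difference is at most $\varepsilon D(\rho)+C\rho A(\rho)$. This proves the first two statements.

Finally let $\mathcal M(v)=0$. By the second statement with exponent $\sigma$, $v$ is bounded in $C^{1,\sigma}$. So $w=v(\cdot+\delta,\cdot)-v$ solves a linear equation whose coefficients differ from those of $L$ by functions that are uniformly small and bounded in $C^\sigma$. Freezing them gives (4.8) with $\Lambda=0$. Hence $\|w\|_t\le C|\delta|$, and $\partial_tv$ is bounded in $C^{1,\beta}$.

Write $\nabla v+G(s,v,\nabla v)=(Z_1,Z_2)$. Then $\partial_tZ_1$ and $\partial_tZ_2$ are bounded in $C^\beta$, and by the equation so is $\partial_sZ_2$. Thus $Z_2$ is bounded in $C^{1,\beta}$, and the implicit function theorem gives the same bound for $\partial_sv$. $\square$

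In particular, the field $u$ of Proposition 3.7 satisfies $\|u\|_t\to0$, and $E=\Sigma(u)$ is balanced.

## 5. The equation on the cylinder

If $Lw=0$ over an interval, then by (2.5)
$$\langle w(t),\phi_j\rangle\ \text{ is a combination of }\ e^{(1-\lambda_j)t}\ \text{ and }\ e^{(1+\lambda_j)t},\tag{5.1}$$
or of $e^t$ and $te^t$ when $\lambda_j=0$. Let $\mathcal K$ be the eigenspace for $\lambda=1$, that is, the space of solutions that do not depend on $t$.

**Lemma 5.2.** *Let $-1<a<b$ be such that $(a,b)\cap\Gamma=\emptyset$. There is a linear operator $\mathcal G=\mathcal G_{a,b}$ such that $L\mathcal Gf=f$ on $\mathbb R\times K$ and*
$$\|\mathcal Gf\|_t\le C\sum_{k\le t}e^{-b(t-k)}[f]_k+C\sum_{k>t}e^{a(k-t)}[f]_k,\tag{5.3}$$
*whenever these sums over the integers converge.*

Write $f=\sum f_k$ with a partition of unity $\zeta(t-k)$ supported in $|t-k|\le1$. By translation invariance it is enough to treat $f_0$, normalized so that $\sup_t[f_0]_t\le1$. We solve for $W=e^{-t}w$, for which $L$ becomes the Dirichlet form.

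On the modes with $\lambda_j\ge1+b$ this form is coercive. So there is a solution of bounded norm in $H^1(\mathbb R\times K)$, and by (5.1) its $L^2(K)$ norm is $O(e^{-(1+b)|t|})$ for $|t|\ge1$.

The other modes are finitely many, and satisfy $\lambda_j\le1+a$. For each of them, take the solution of the ordinary differential equation that vanishes for $t\ge1$. By (5.1), its contribution to $w$ is $O(e^{a|t|})$ for $t\le-1$.

Thus $\|w\|_{L^2(Q_t)}$ is $O(e^{-bt})$ for $t\ge0$ and $O(e^{a|t|})$ for $t\le0$. We conclude with (4.7). $\square$

**Lemma 5.4.** *There is $\delta_0>0$ with the following property. If $w$ is a field on $\mathbb R\times K$ with $\sup_t\|w\|_t<\infty$, then for each integer $k$ there is $\xi_k\in\mathcal K$ such that*
$$\|w-\xi_k\|_k\le C\sum_je^{-\delta_0|j-k|}[Lw]_j.$$

Split $f=Lw$ as above, and set $w_j=\mathcal G_{0,\gamma}f_j$. The previous proof shows that $w_j$ decays exponentially to the right of $j$. It also shows that, for some $\xi^{(j)}\in\mathcal K$, $w_j-\xi^{(j)}$ decays exponentially to the left of $j$. Hence
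$$w^*=\sum_{j\le k}w_j+\sum_{j>k}(w_j-\xi^{(j)})$$
converges, solves $Lw^*=f$, grows at most linearly, and satisfies the required bound at time $k$. By (5.1), $w-w^*\in\mathcal K$. $\square$

The next lemma produces the stationary model.

**Lemma 5.5.** *Let $\delta>0$, $\delta\notin\Gamma$. Suppose that $\|u\|_t\to0$, and that $[f]_t\le Ce^{-\delta t}$ for large $t$. Then there is a field $w$ with $\|w\|_t\le Ce^{-\delta t}$ such that $\mathcal M(u+w)=\mathcal M(u)-f$ for large $t$.*

After a translation in $t$, we may assume that $\|u\|_t$ and $e^{\delta t}[f]_t$ are at most $\varepsilon$ for $t\ge-5$. Let $\zeta(t)$ be smooth, with $\zeta=0$ for $t\le0$ and $\zeta=1$ for $t\ge1$. Choose $0<a<\delta<b$ with $(a,b)\cap\Gamma=\emptyset$. By (4.2) and (5.3), the map
$$w\longmapsto-\mathcal G_{a,b}\big(\zeta f+\zeta N(u+w)-\zeta N(u)\big)$$
is, for $\varepsilon$ small, a contraction of the ball of radius $C\varepsilon$ for the norm $\sup_te^{\delta t}\|w\|_t$. Its fixed point is the desired field. $\square$

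**Proposition 5.6.** *Suppose that $\|u\|_t\to0$ and $[\mathcal M(u)]_t\le Ce^{-\beta t}$. Define $\omega$ by (1.6) with $\alpha=2\beta$. Then either $\|u\|_t\le C\omega(e^{-t})$ for large $t$, or $\Sigma(u)$ satisfies (1.8).*

Multiply $u$ by a cutoff function, so that it is defined on the whole cylinder and vanishes for $t\le0$. Set $m_j=\|u\|_j$. By (4.2),
$$[Lu]_j\le C(m_j^2+e^{-\beta j}),\qquad\text{and}\qquad [Lu]_j=0\ \text{ for }j\le-3.\tag{5.7}$$
Fix $\delta>0$ with $3\delta<\min(\delta_0,\beta)$.

First suppose that $m_j\le Ce^{-\delta j}$. Then $u-\mathcal G_{0,\gamma}Lu$ is a bounded solution of $Lw=0$ that tends to $0$ at $+\infty$. It vanishes by (5.1), and so
$$\|u\|_t\le C\sum_{j\le t}e^{-\gamma(t-j)}[Lu]_j+C\sum_{j>t}[Lu]_j.\tag{5.8}$$
As long as $2\delta\le\min(\beta,\gamma)$, (5.7) and (5.8) allow us to replace $\delta$ with $3\delta/2$ in the bound on $m_j$. Once $2\delta>\min(\beta,\gamma)$, the terms $m_j^2$ contribute $O(e^{-\min(\beta,\gamma)t})$ to (5.8). The terms $e^{-\beta j}$ contribute the same amount, with an extra factor $t$ when $\beta=\gamma$. This is the first alternative.

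Now suppose that $e^{\delta j}m_j$ is unbounded. Set $\mu_k=\max_je^{-\delta|j-k|}m_j$, and notice that $\mu_k\ge ce^{-\delta k}$ for $k\ge0$. Lemma 5.4 and (5.7) give
$$\|u-\xi_k\|_k\le C\mu_k^2.\tag{5.9}$$
The $\xi_k$ do not depend on $t$, and consecutive windows overlap. Hence $|m_{k\pm1}-m_k|\le C\mu_k^2$.

Let $j=j(k)$ realize the maximum in $\mu_k$. Then $\mu_j=m_j>0$. Also $j(k)\to\infty$, because $e^{\delta j}m_j$ is unbounded. If $j\ne k$, the neighbor $j'$ of $j$ on the side of $k$ satisfies $m_{j'}\le e^{-\delta}m_j$. For $k$ large this contradicts $|m_{j'}-m_j|\le Cm_j^2$.

Thus $\mu_k=m_k$ for all large $k$. Then $|m_{k+1}-m_k|\le Cm_k^2$, the increments of $1/m_k$ are bounded, and $m_k\ge c/k$.

On each edge, $\xi_k$ solves $\xi''+\xi=0$, so its norm is controlled by its supremum on the middle thirds of the edges. There $\operatorname{dist}(F_u,X)=|u|$. So (5.9) gives $\sup_K\operatorname{dist}(F_u(t,\cdot),X)\ge c/t$ for large $t$, and (1.8) follows. $\square$

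## 6. Diffeomorphisms, and proofs of Theorems 1.4 and 1.7

In the next two lemmas, $\omega$ is any function which, near $0$, is nondecreasing, tends to $0$, and has $\omega(r)/r^\beta$ nonincreasing. This is the case for $r^\beta$ and for (1.6).

**Lemma 6.1.** *Let $\Sigma(v)$ be balanced, with $\|v\|_t\to0$. Let $g:\Sigma(v)\to\mathbb R^m$ be continuous, with $\|g\circ P_v\|_t\le Ce^{-t}\omega(e^{-t})$. Suppose that the three conormal derivatives of $g$ add up to $0$ along the singular curves. Then, near $0$, $g$ is the restriction of a $C^{1,\omega}$ map on $\mathbb R^n$ whose differential vanishes at $0$.*

At a singular point $P_v(t,0)$, the only relation between the conormals is $\sum\nu_i=0$. So the three differentials of $g$ come from a single linear map on the three-dimensional space spanned by the tangent cone. Extend it by $0$ on the orthogonal complement, and call the result $A_0(t)$.

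On the faces set $A=dg\circ\pi+\chi(s)A_0(t)\circ(I-\pi)$, where $\pi$ is the projection on the tangent plane, and set $A(0)=0$. Then $A$ is continuous on $\Sigma(v)$ and extends $dg$. Where $|x|\simeq r$, it has size $O(\omega(r))$ and $C^\beta$ seminorm $O(r^{-\beta}\omega(r))$. Our conditions on $\omega$ give $|A(x)-A(y)|\le C\omega(|x-y|)$.

Integrating along a path in $\Sigma(v)$ of length at most $C|x-y|$, we get
$$|g(y)-g(x)-A(x)(y-x)|\le C|x-y|\,\omega(|x-y|).$$
These are the hypotheses of Whitney's extension theorem in the class $C^{1,\omega}$ [Gl]. $\square$

**Lemma 6.2.** *Let $\Sigma(u)$ and $\Sigma(v)$ be balanced. Suppose that $\|v\|_t\to0$, that $v$ is bounded in $C^{2,\beta}$ on each face, and that $\|u-v\|_t\le C\omega(e^{-t})$. Then $\Sigma(u)$ is $C^{1,\omega}$-equivalent to $\Sigma(v)$.*

The map $P_u\circ P_v^{-1}$ need not satisfy the conormal condition, so we correct it. Along $\{s=0\}$, define $n_i^u(t)\in\mathbb R^2$ by $dP_u(n_i^u)=e^{-t}\nu_i^u$, where $\nu_i^u$ is the inner unit conormal of the $i$-th face of $\Sigma(u)$. This vector is close to $\partial_s$, and is a smooth function of $(u,\nabla u)(t,0)$.

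Set $b_i=(n_i^u-n_i^v)/ds(n_i^v)$. Its $C^\beta$ norm near $t$ is $O(\omega(e^{-t}))$. On the $i$-th face, put
$$S(t,s)=(t,s)+\chi(s)\int_t^{t+s}b_i(t')\,dt',$$
and let $S$ be the identity away from the vertices. Then $\|S-\mathrm{id}\|_t\le C\omega(e^{-t})$, $S$ is the identity on $\{s=0\}$, and $dS(n_i^v)=n_i^u$ there.

So $P_u\circ S\circ P_v^{-1}=\mathrm{id}+g$ maps $\Sigma(v)$ onto $\Sigma(u)$ near $0$, and its differential sends $\nu_i^v$ to $\nu_i^u$. Since both sets are balanced, $g$ satisfies the conormal condition. Next,
$$g\circ P_v=(P_u-P_v)\circ S+\int_0^1dP_v\big(z+\lambda(S(z)-z)\big)\,(S(z)-z)\,d\lambda.$$
Both terms have $\|\cdot\|_t\le Ce^{-t}\omega(e^{-t})$; for the second we use the $C^{2,\beta}$ bound on $v$. Extend $g$ by Lemma 6.1, and take $\Phi=\mathrm{id}+g$. $\square$

**Proof of Theorem 1.4.** By Sections 3 and 4, $X$ is unique and $E=\Sigma(u)$ is balanced, with $\|u\|_t\to0$ and (4.5). Apply Lemma 5.5 with $\delta=\beta$ and $f=\mathcal M(u)$. We get a field $v$ with $\mathcal M(v)=0$ and $\|u-v\|_t\le Ce^{-\beta t}$.

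By Lemma 4.6, $v$ is bounded in $C^{2,\beta}$. By Lemma 2.7, $M=\Sigma(v)$ is balanced and stationary. Lemma 6.2 gives the $C^{1,\beta}$-equivalence. The almost-minimality of $M$ is checked at the end of Section 7. $\square$

**Proof of Theorem 1.7.** Apply Proposition 5.6 to $u$ and, in its first case, Lemma 6.2 with $v=0$. If $X$ has full length, then (3.2) gives $d_{0,r}(E,X)\le Cr^{\beta_0}$, which excludes (1.8). $\square$

**Remark 6.3.** Finitely many parameters suffice to describe the models. Translate $t$ and choose $\zeta$ as in Lemma 5.5, and set $u_0=\zeta u$. Run the contraction with $u_0$ in place of $u$, and $Lu_0+\zeta N(u_0)$ in place of $\zeta f$. The resulting model $v$ solves $Lv+\zeta N(v)=0$ on the whole cylinder. It is small for $t\ge-3$, and $O(e^{-\beta t})$ at $-\infty$.

Take $\eta\in(0,1/2)$ with $[-2\eta,0)\cap\Gamma=\emptyset$, and set $\xi_v=v+\mathcal G_{-2\eta,-\eta/2}(\zeta N(v))$. By (5.1) and (5.3), $\xi_v$ lies in the finite-dimensional space spanned by the fields $e^{(1-\lambda_j)t}\phi_j$ with $1\le\lambda_j\le1+\beta$. For two such models, (4.2) and (5.3) give
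$$\sup_{t\ge-3}e^{-\eta t}\|v-v'\|_t\le C|\xi_v-\xi_{v'}|.$$
So $v$ is a Lipschitz function of $\xi_v$.

## 7. The converse

The point is that a perturbation with slope $\varepsilon$ only costs $\varepsilon^2$.

**Lemma 7.1.** *Let $Z\ni x$ be almost minimal in $B(x,10r)$ with gauge $h$, and suppose that $H^2(Z\cap B(x,5r))\le Cr^2$. Let $g:Z\cap B(x,5r)\to\mathbb R^n$ be $\varepsilon$-Lipschitz, with $\varepsilon\le1/10$ and $g(x)=0$. Suppose that $E$ coincides in $B(x,2r)$ with the image of $\mathrm{id}+g$. Then, for every deformation that takes place in $B(x,r)$,*
$$H^2(E\setminus\Psi_1(E))\le H^2(\Psi_1(E)\setminus E)+C\big(\varepsilon^2+h(15r)\big)r^2.$$

Extend $g$ to an $\varepsilon$-Lipschitz map on $\mathbb R^n$. Let $\psi$ be its product with a cutoff function equal to $1$ on $B(x,3r)$ and supported in $B(x,4r)$. The set $E'=(\mathrm{id}+\psi)(Z)$ coincides with $E$ in $B(x,2r)$. With all areas measured in $B(x,5r)$, Lemma 4.3 and the area bound in its proof give
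$$H^2(E')\le H^2(Z)+C\big(\varepsilon\,h(15r)^{1/2}+\varepsilon^2\big)r^2.$$
On the other hand, $\Psi_1(E')$ is a deformation of $Z$, so $H^2(Z)\le H^2(\Psi_1(E'))+Ch(15r)r^2$. Add the two estimates, and notice that
$$H^2(E')-H^2(\Psi_1(E'))=H^2(E\setminus\Psi_1(E))-H^2(\Psi_1(E)\setminus E).\qquad\square$$

Let $A$ be a large constant, depending on $X$. A ball $B(x,r)$ centered on a small Lipschitz perturbation of $X$ is *good* in each of the following cases:

- $x=0$;
- $x$ is on a singular curve and $|x|\ge Ar$;
- $B(x,Ar)$ meets neither the origin nor a singular curve.

Its *level* is $R=\max(r,|x|)$. Every ball centered on the set lies in a good ball whose radius is at most $(A+1)^2$ times larger. So it is enough to check (1.2) in good balls.

**Lemma 7.2.** *Let $R=e^{-T}$ be small. On $[T-10,\infty)\times K$, let $v$ be a small field, bounded in $C^2$ on each face, and let $P$ be a continuous map to $\mathbb R^n$ with*
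$$\|P-P_v\|_t\le CR^\beta e^{-t}\quad\text{for }t\ge T-8.\tag{7.3}$$
*Let $E$ be the image of $P$ with $0$ added, and suppose that $E$ and $M=\Sigma(v)$ are balanced. If one of these sets is almost minimal in $B(0,100R)$ with gauge $Cr^{2\beta}$, then the other satisfies (1.2), with error $C'r^{2+2\beta}$, for deformations in its good balls $B(x,r)$ of level $R$. The constant $C'$ does not depend on $R$.*

We show that, near the ball, $E$ is the image of an isometric copy of $M$ by a map $\mathrm{id}+g$, where $g$ vanishes at the center and is $Cr^\beta$-Lipschitz. The inverse map has the same form, so Lemma 7.1 then applies in both directions.

If $x=0$, take $\mathrm{id}+g=P\circ P_v^{-1}$ and use (7.3).

Otherwise the center is $P(z)$ or $P_v(z)$ for some point $z$ of the cylinder, and we work within distance $\rho=Cr/R$ of $z$. By the choice of $A$, this region is either a disk in one face, or three half-disks centered at $z$. The tangent cones to $M$ at $P_v(z)$ and to $E$ at $P(z)$ are both planes, or both of type $\mathbb Y$, and they are $CR^\beta$-close. So there is an isometry $\mathcal I$, with linear part $\mathcal O$ and $|\mathcal O-I|\le CR^\beta$, that sends $P_v(z)$ to $P(z)$ and one tangent cone to the other, face by face.

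On each face, let $S$ be the affine map that fixes $z$ and satisfies $dP(z)\,dS=\mathcal O\,dP_v(z)$. Then $|dS-I|\le CR^\beta$. In the singular case these three maps preserve the half-planes and agree on $\{s=0\}$.

Set $H=P\circ S-\mathcal I\circ P_v$ and $\Delta=dP_v-dP_v(z)$. By (7.3), $dP=dP(z)+\Delta+O(R^{1+\beta}\rho^\beta)$. Hence
$$dH=(\Delta\circ S)\,dS-\mathcal O\Delta+O(R^{1+\beta}\rho^\beta).$$
Since $\Delta$ is $CR$-Lipschitz and vanishes at $z$, the first two terms add up to $O(R^{1+\beta}\rho)$. Thus $|dH|\le CR\,r^\beta$ and $H(z)=0$. We can take $g=H\circ(\mathcal I\circ P_v)^{-1}$. $\square$

**Proof of Theorem 1.5.** By Proposition 3.7 and Lemmas 2.7 and 4.6, $M=\Sigma(v)$ is balanced, with $v$ small and bounded in $C^{2,\beta}$. If $E=\Phi(M)$, then $P=\Phi\circ P_v$ satisfies $\|P-P_v\|_t\le Ce^{-(1+\beta)t}$. So Lemma 7.2 applies at all small levels. $\square$

In the proof of Theorem 1.4, the map $P=P_u$ satisfies the same bound. Using Lemma 7.2 in the other direction, we see that the model $M$ is $\alpha$-almost minimal. That proof is now complete.

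## 8. Examples, and a proof of Theorem 1.11

We start with part (a). Let $y_0$ be an interior point of an edge $e$, and let $\nu\in\Pi_e^\perp$ be a unit vector. On the sphere, let $\zeta(y)$ be $|y-y_0|^{1+\beta}$ times a bump function supported near $y_0$. Set $\Phi(x)=x+|x|^{1+\beta}\zeta(x/|x|)\nu$.

The set $E=\Phi(X)$ is balanced, so it is $\alpha$-almost minimal by Theorem 1.5, and $d_{0,r}(E,X)\simeq r^\beta$. Along the ray through $y_0$, it is a surface of class $C^{1,\beta}$ and no better. Since $C^1$ stationary surfaces are smooth, (a) follows.

Next we compute $\Gamma(X)$ when $X\subset\mathbb R^3\subset\mathbb R^n$. The components of an eigenfield in $(\mathbb R^3)^\perp$ solve the scalar problem
$$\psi''+\lambda^2\psi=0,\qquad\psi\text{ continuous},\qquad\sum_i\psi_i'(p)=0\text{ at each vertex}.\tag{8.1}$$
The component in $\mathbb R^3$ has the form $b\;c\times c'$, with $b''+\lambda^2b=0$. At a vertex, the $b_i$ add up to $0$ and the $b_i'$ are equal. For $\lambda>0$, the map $b\mapsto b'$ identifies this problem with (8.1).

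For a plane the possible values of $\lambda$ are the integers, so $\gamma=1$. For $\mathbb Y$ and $\mathbb T$, all edges have the same length $l$. When $\sin\lambda l\ne0$, (8.1) says that the values of $\psi$ at the vertices form an eigenvector of the adjacency matrix, with eigenvalue $3\cos\lambda l$.

For $\mathbb Y$ we have $l=\pi$, and the eigenvalues are $\pm3$. So $\lambda$ is an integer. Taking $\psi=\cos2s$ on each edge shows that $\gamma=1$.

For $\mathbb T$ we have $l=\arccos(-1/3)$, and the eigenvalues are $3$ and $-1$. So the only possible value of $\lambda l$ in $(l,2\pi-l)$ is $\pi$. It does occur: take $\psi_0=\pm\sin(\pi s/l)$, with alternating signs along a cycle of four edges, and $\psi_0=0$ on the other two. This proves (1.9), and also that
$$(\gamma,2\gamma)\cap\Gamma(\mathbb T)=\emptyset,\qquad\tfrac12<\gamma<1.$$

Part (b) follows from (a) unless $X=\mathbb T$ and $\alpha\ge2\gamma$. For $\alpha>2\gamma$ it follows from the next lemma, which we shall also need for the borderline case. From now on $X=\mathbb T\subset\mathbb R^3$ and $\lambda=1+\gamma$.

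**Lemma 8.2.** *There is a set $\Sigma(v)$, minimal near $0$, such that $\|v-e^{-\gamma t}\phi\|_t\le Ce^{-t}$, where $\phi\ne0$ is an eigenfield for $\lambda$. Here the norms are taken with any fixed $\beta\in(\gamma,1)$.*

*A minimizing partition.* We use the paired calibration of Lawlor and Morgan [LM]. Let $a_1,\dots,a_4$ be the vertices of a regular tetrahedron centered at $0$, with unit edges $a_{ij}=a_i-a_j$. The chambers of $\mathbb T$ are $\Omega_i=\{x:\langle x,a_{ij}\rangle>0\text{ for all }j\ne i\}$, and its faces are $\mathbb T_{ij}=\overline\Omega_i\cap\overline\Omega_j$.

By Lemma 6.1 and a dilation, there is $\psi\in C^1(\mathbb R^3)$ with $\psi(ry)=r^\lambda\psi_0(y)$ for $y\in K$ and $r\le3$. Set $b_{ij}=\nabla\psi\times a_{ij}$ and $\phi_0=-\lambda^{-1}\psi_0'\;c\times c'$. Let $Y$ be a compactly supported Lipschitz vector field with $Y(ry)=r^\lambda\hat\phi_0(y)$ for $y\in K$ and $r\le3$. In polar coordinates one checks that the tangential gradient of $\langle Y,a_{ij}\rangle$ on $\mathbb T_{ij}$ is $-b_{ij}$. So the interfaces of the sets $\Omega_i^\varepsilon=(\mathrm{id}+\varepsilon Y)(\Omega_i)$ have unit normal $a_{ij}+\varepsilon b_{ij}+o(\varepsilon)$ in $B(0,2)$.

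Among the partitions into four sets of locally finite perimeter that agree with $(\Omega_i^\varepsilon)$ outside $B=B(0,1)$, let $(Z_i)$ minimize the total area in $B(0,2)$ of the interfaces $Z_{ij}$. In $B$ the interfaces form a stationary integral varifold. By the monotonicity formula, its support $M_\varepsilon$ differs from $\bigcup Z_{ij}$ by a null set, and has density at least $\pi$ at each of its points.

The set $M_\varepsilon$ is minimal in $B$. Indeed, represent each $Z_i\cap B$ by a union of components of $B\setminus M_\varepsilon$. Given a deformation and a point $y\in B\setminus\Psi_1(M_\varepsilon)$, the four degrees $\deg(\Psi_1,Z_i\cap B,y)$ add up to $1$. Assign $y$ to the first $i$ with a nonzero degree. This defines a competing partition whose interfaces in $B$ lie in $\Psi_1(M_\varepsilon)$.

*The normals.* Let $\nu$ be the normal to $Z_{ij}$ that points into $Z_i$, and write $\int_Z$ for $\sum_{i<j}\int_{Z_{ij}\cap B(0,2)}$. The vector fields $a_i$ and $\nabla\psi\times a_i$ are divergence free. So $\int_Z\langle a_{ij},\nu\rangle$ and $\int_Z\langle b_{ij},\nu\rangle$ take the same values for $(Z_i)$ as for $(\Omega_i^\varepsilon)$. By minimality,
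$$\int_Z|\nu-a_{ij}|^2\le\int_{\Omega^\varepsilon}|\nu-a_{ij}|^2\le C\varepsilon^2.\tag{8.3}$$

Hence any limit of $\mathbf 1_{Z_i}$ as $\varepsilon\to0$ is nondecreasing in every direction of $\overline\Omega_i$. Follow the lines parallel to a vector of $\mathbb T_{ij}$ until they leave $B$: this shows that the limit vanishes on $\{\langle x,a_{ij}\rangle<0\}$. So $Z_i\to\Omega_i$ in $L^1$.

The three vectors $a_{ij}$, $j\ne i$, are independent. Thus (8.3) and the weak convergence of $D\mathbf 1_{Z_i}$ imply that $H^2|_{Z_{ij}}\to H^2|_{\mathbb T_{ij}}$ weakly. In particular $M_\varepsilon\to\mathbb T$ in $B$. Expanding the square and using $\langle a_{ij},b_{ij}\rangle=0$, we get
$$\int_Z|\nu-a_{ij}-\varepsilon b_{ij}|^2\le\int_{\Omega^\varepsilon}|\nu-a_{ij}-\varepsilon b_{ij}|^2+o(\varepsilon^2)=o(\varepsilon^2).\tag{8.4}$$

*The vertex.* Fix $r<1$. For $\varepsilon$ small, Lemma 3.5 shows that exactly four singular curves cross $\partial B(0,r)$, and they touch four different triples of sets $Z_i$. This triple is constant along an arc of $Y$-points, so no such arc joins two of the crossings. Therefore $B(0,r)$ contains a tetrahedral point.

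We thus have tetrahedral points $x_\varepsilon\to0$. By (3.3), the tangent cone at $x_\varepsilon$ is $\mathcal O\mathbb T$, for a rotation $\mathcal O\to I$. By (3.3) and Lemma 3.5, $\mathcal O^{-1}(M_\varepsilon-x_\varepsilon)=\Sigma(v)$ for $t\ge2$, where $v\to0$ in $W^{1,\infty}$ as $\varepsilon\to0$, and the face over $\mathbb T_{ij}$ corresponds to $Z_{ij}$. Also $\mathcal M(v)=0$, so $\|v\|_t=O(e^{-\gamma t})$ by (3.2) and Proposition 5.6.

*The expansion.* The constants below do not depend on $\varepsilon$. Let $\mu$ be the $L^2$ norm of $v$ on $[2,30]\times K$. Let $\tilde v$ be $v$ times a cutoff function that rises from $0$ to $1$ on $[14,15]$. By Lemma 4.6 and (4.2), $[L\tilde v]_j\le C\mu$ for $j\le17$, and $[L\tilde v]_j\le C\|v\|_j^2$ afterwards.

By (5.8), the finite number $m=\sup_te^{t/2}\|\tilde v\|_t$ satisfies $m\le C\mu+o(1)\,m$. Hence $m\le C\mu$ and $[L\tilde v]_j\le C\mu e^{-j}$. Now $\tilde v-\mathcal G_{\gamma,2\gamma}L\tilde v$ solves $Lw=0$ and is $O(e^{-\gamma t})$ on the whole line. By (5.1) it equals $e^{-\gamma t}\phi$, with $\phi$ in the eigenspace for $\lambda$. So
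$$\|v-e^{-\gamma t}\phi\|_t\le C\mu e^{-t}\quad\text{for }t\ge18.\tag{8.5}$$

It remains to see that $\phi\ne0$ for $\varepsilon$ small. Suppose that $\phi=0$ along a sequence $\varepsilon\to0$. Then (8.5) gives
$$|\nu-\mathcal Oa_{ij}|\le C\mu r\quad\text{on }Z_{ij}\cap B(x_\varepsilon,r),\qquad r=e^{-T},\ T\ge30.\tag{8.6}$$
With (8.3), this shows that $q=\max|\mathcal Oa_{ij}-a_{ij}|$ satisfies $q\le C\mu r+C\varepsilon/r$.

The function $W=e^{-t}v$ is the height of $\Sigma(v)$ above the plane of the face. So $|\partial_tW|\le Ce^{-t}|\nu-\mathcal Oa_{ij}|$, and $\|\partial_tW\|_2\le C(\varepsilon+q)$ by (8.3). Integrating from time $T$, where $|W|\le C\mu r^2$, we find
$$\mu\le C\sqrt T\,(\varepsilon+\mu r+\varepsilon/r)+C\mu r^2.$$
Fixing $T$ large, we obtain $\mu\le C\varepsilon$.

Now (8.6) says that $\nu/\varepsilon$ oscillates by at most $Cr$ on $Z_{ij}\cap B(x_\varepsilon,r)$. By (8.4) and the weak convergence of the interfaces, the mean oscillation of $b_{ij}$ on $\mathbb T_{ij}\cap B(0,r)$ is at most $Cr$, for all small $r$. But on a face where $\psi_0\ne0$, $b_{ij}$ is nonzero and homogeneous of degree $\gamma<1$. This is a contradiction. $\square$

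We are left with $\alpha=2\gamma$, and we take $\beta=\gamma$. Let $v$ and $\phi$ be as in Lemma 8.2, and set $u_0=te^{-\gamma t}\phi$. A direct computation gives $Lu_0=2\lambda e^{-\gamma t}\phi$. Also $[N(u_0)]_t\le Ce^{-t}$, because $2\gamma>1$. Lemma 5.5, with $\delta=1$ and $f=N(u_0)$, gives a field $u$ such that
$$\|u-u_0\|_t\le Ce^{-t},\qquad\mathcal M(u)=2\lambda e^{-\gamma t}\phi.$$
The set $E=\Sigma(u)$ is balanced by Lemma 2.7, and $d_{0,r}(E,\mathbb T)\simeq r^\gamma\log(1/r)$.

To prove that $E$ is $\alpha$-almost minimal, we compare it with a different minimal set at each level $R=e^{-T}$. Set $v_T(t)=v(t-\gamma^{-1}\log T)$. Then $\Sigma(v_T)=T^{-1/\gamma}\Sigma(v)$ is minimal in $B(0,100R)$ for $T$ large. For $t\ge T-8$,
$$\|u-v_T\|_t\le C(1+|t-T|)e^{-\gamma t}+CT^{1/\gamma}e^{-t}\le CR^\gamma.$$
So Lemma 7.2 applies to $v_T$ and $P=P_u$, with uniform constants. This completes the proof of (b).

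For (c), suppose that this set $E$ is $C^{1,\gamma}$-equivalent to a stationary set $M$. By Theorem 1.7, $M$ is then a $C^1$ image of $\mathbb T$ with differential $I$ at $0$. The last step of the proof of Lemma 3.5 writes $M=\Sigma(v')$, with $v'$ tending to $0$ in $W^{1,\infty}$, and $\mathcal M(v')=0$. Since (1.8) fails for $M$, Proposition 5.6 with an exponent in $(\gamma,1)$ gives $d_{0,r}(M,\mathbb T)\le Cr^\gamma$. Then $d_{0,r}(E,\mathbb T)\le Cr^\gamma$, which is false. Theorem 1.11 follows. $\square$

**Remark 8.7.** Let $X$ be any minimal cone, and let $\phi\ne0$ be an eigenfield for $\lambda=1+\gamma(X)$. Apply Lemma 5.5 to $u=e^{-\gamma t}\phi$, with $f=N(u)$ and $\delta\in(\gamma,2\gamma)\setminus\Gamma$. We obtain a stationary set $M$ with $d_{0,r}(M,X)\simeq r^{\gamma(X)}$.
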